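# Finiteness of monodromies without Kähler or compactness hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Delzant proved that the fundamental group of a compact Kähler manifold admits only finitely many monodromies of holomorphic families of genus $g$ curves that do not factor through a curve. We prove this for every finitely presented group and for all bases that are Zariski open in a compact complex manifold, Kähler or not. Consequently, the number of non-isotrivial families of a given type over such a base is bounded in terms of its fundamental group alone. The main step is group-theoretic: a finitely presented group with infinitely many conjugacy classes of non-elementary homomorphisms to a mapping class group virtually surjects onto a non-abelian free group, and this quotient detects the finitely generated normal subgroups that the homomorphisms kill.

## 1. Introduction

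Fix a surface $S$ of genus $g$ with $n$ punctures, where $3g-3+n\ge2$. Let $\mathrm{Mod}$ be its mapping class group and $\mathcal T$ its Teichmüller space. A subgroup of $\mathrm{Mod}$ is *non-elementary* if it contains two independent pseudo-Anosov elements. A homomorphism is non-elementary if its image is.

A holomorphic *family* of type $(g,n)$ over a connected complex manifold $X$ amounts to a homomorphism $\pi_1X\to\mathrm{Mod}$, the *monodromy*, and an equivariant holomorphic map $\Phi:\widetilde X\to\mathcal T$, up to the action of $\mathrm{Mod}$. Its *variation* is the generic rank of $\Phi$. It is *isotrivial* if $\Phi$ is constant.

We call $X$ *compactifiable* if it is the complement of a proper closed analytic subset in a compact connected complex manifold. If that manifold can be chosen Kähler, $X$ is *quasi-Kähler*. All compact complex manifolds and all smooth algebraic varieties are compactifiable.

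### Previous results

Over a fixed algebraic curve there are finitely many non-isotrivial families of a given type (Parshin [Par], Arakelov [Ara], Imayoshi–Shiga [IS]). For $n=0$, Caporaso [Cap] bounded their number in terms of $g$ and the topological type of the base, and Heier [Hei] made the bound effective. The algebro-geometric uniform bounds for higher-dimensional bases require the base to vary in a bounded family [Cap, KL].

The best result I know that depends only on the fundamental group is Delzant's [Del, Theorem 1 and Proposition 16]. For a fixed group $\Gamma$, only finitely many conjugacy classes of homomorphisms $\Gamma\to\mathrm{Mod}$ are monodromies of families of variation at least $2$ over **compact Kähler** manifolds with fundamental group $\Gamma$. Both hypotheses enter his proof through harmonic maps to trees.

In group theory, Behrstock, Druţu and Sapir [BDS] proved that a finitely presented group with infinitely many conjugacy classes of homomorphisms to $\mathrm{Mod}$ virtually acts on a simplicial tree without a fixed point. They mention stronger results announced by Groves.

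### New results

**Theorem A.** *Let $\Gamma$ be any finitely presented group. Up to conjugacy, only finitely many homomorphisms $\varphi:\Gamma\to\mathrm{Mod}$ have the following property: there are a compactifiable manifold $X$ and a homomorphism $\rho:\pi_1X\to\Gamma$ with image of finite index, such that $\varphi\circ\rho$ is the monodromy of a family of variation at least $2$.*

Delzant's theorem is the case where $X$ is compact Kähler and $\rho$ is an isomorphism. In Theorem A, the manifold $X$, its fundamental group and the index may all vary with $\varphi$.

**Theorem B.** *For each finitely presented group $\Gamma$ there is a number $N(\Gamma,g,n)$ such that every compactifiable manifold with fundamental group $\Gamma$ carries at most $N(\Gamma,g,n)$ isomorphism classes of non-isotrivial families of type $(g,n)$.*

Both rest on the next theorem. For non-elementary homomorphisms it upgrades the virtual splitting of [BDS] to a virtual free quotient.

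**Theorem C.** *Let $\Gamma$ be finitely presented, and let $\varphi_k:\Gamma\to\mathrm{Mod}$, $k\in\mathbb N$, be non-elementary and pairwise non-conjugate. Then there are a finite-index subgroup $\Gamma'\le\Gamma$, an epimorphism $\theta:\Gamma'\to F$ onto a non-abelian free group, and an infinite set $\mathcal K\subset\mathbb N$ with the following property. For every $k\in\mathcal K$ and every finitely generated $N\le\Gamma'$ whose normalizer has finite index,*
$$\varphi_k(N)=1\iff\theta(N)=1 .$$

It also gives the non-compact version of Delzant's factorization theorem, for homomorphisms that need not be monodromies.

**Corollary D.** *Let $X$ be quasi-Kähler. For all but finitely many conjugacy classes of non-elementary homomorphisms $\varphi:\pi_1X\to\mathrm{Mod}$, some finite unramified cover of $X$ maps holomorphically onto a curve, with connected general fibre, so that $\varphi$ kills the fundamental group of the general fibre.*

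The two remaining geometric hypotheses in Theorem A cannot be dropped.

* For each $f\in\mathrm{Mod}$ of infinite order, $\mathcal T/\langle f\rangle$ has fundamental group $\mathbb Z$ and carries a family of maximal variation with monodromy $1\mapsto f$. So some condition on $X$ is needed.
* A suitable finite cover of a Teichmüller curve has a free monodromy group $V$ of finite index in its normalizer. Precomposing with $\mathrm{Aut}(V)$ gives infinitely many conjugacy classes of variation $1$.

**Method.** Following Delzant, we pass to limits of homomorphisms and exploit finitely generated normal subgroups. In place of harmonic maps, we construct a splitting that remains visible in finite quotients (§3) and convert it into a free quotient (§4). The conversion adapts Lubotzky's argument for separable edge groups [Lub]. In §5 the implication $\Rightarrow$ of Theorem C lets us descend from $X$ to a quasi-projective variety, and the implication $\Leftarrow$ then shows that the family comes from a curve.

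## 2. Standard facts on mapping class groups

A *domain* is an isotopy class of connected essential subsurfaces $Y\subseteq S$ other than pairs of pants. Its complexity $\xi(Y)$ is $0$ for an annulus, and otherwise the number of curves in a pants decomposition. Its curve graph $\mathcal C(Y)$ is hyperbolic [MM1]. A complete clean marking $\mu$ has a projection $\pi_Y(\mu)\subset\mathcal C(Y)$ of uniformly bounded diameter, and $d_Y$ denotes the distance between projections [MM2].

Fix a torsion-free normal subgroup $M_0\le\mathrm{Mod}$ of finite index such that, for all $f\in M_0$:

* if a non-zero power of $f$ fixes a curve, then $f$ fixes it [Iv];
* for each domain $Y$, either $fY=Y$ or $\partial Y$ and $f\partial Y$ intersect essentially [BBF, §5].

We shall shrink $M_0$ once more in §5.

For non-annular $Y$, the image $G_Y$ of $\mathrm{Stab}_{M_0}(Y)$ in $\mathrm{Aut}\,\mathcal C(Y)$ is then torsion-free, and $G_S=M_0$. It acts acylindrically on $\mathcal C(Y)$ ([Bow]; for Farey graphs this is classical). That is, for each $r$ there are $R,N$ such that at most $N$ elements move each of two given points at distance $\ge R$ by at most $r$. For annular $Y$, the graph $\mathcal C(Y)$ is a quasi-line, and $\mathrm{Stab}(Y)$ fixes both of its ends.

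There is a constant $K$ for which the following hold.

* **(M1)** For each $D$, the pairs of markings with $d_Y(\mu,\nu)\le D$ for all $Y$ lie at bounded distance in the marking graph. This graph is locally finite, and $\mathrm{Mod}$ acts on it properly and cocompactly [MM2].
* **(M2)** For each $D$ there is $D'$ such that, if $d_W(\mu,\nu)\le D$ whenever $\xi(W)>m$, then at most $D'$ domains $Y$ of complexity $m$ satisfy $d_Y(\mu,\nu)\ge K$ ([MM2]; see [BHS, Lemma 2.5]).
* **(M3)** If $\partial Y$ and $\partial Z$ intersect essentially, then $\min\{d_Y(\mu,\partial Z),d_Z(\mu,\partial Y)\}\le K$ [Be].
* **(M4)** Any three markings $\mu_1,\mu_2,\mu_3$ have a *centroid* $\nu$: for all $Y$ and $i\ne j$, the set $\pi_Y(\nu)$ lies within $K$ of a geodesic from $\pi_Y(\mu_i)$ to $\pi_Y(\mu_j)$ [BM].

Call a subgroup of $M_0$ *small* if it is abelian or fixes a curve. Finite-index subgroups and infinite normal subgroups of a non-elementary group are non-elementary ([Iv]; [Os, Lemma 7.1]). In particular:

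* **(M5)** A small normal subgroup of a non-elementary subgroup of $M_0$ is trivial.

Closures of subgroups always refer to the profinite topology. The group $M_0$ is residually finite [Gr], so centralizers are closed. The stabilizer of a curve is the centralizer of its Dehn twist. Both $\mathrm{Stab}_{M_0}(Y)$ and the kernel of $\mathrm{Stab}_{M_0}(Y)\to G_Y$ are intersections of curve stabilizers. Hence:

* **(M6)** These stabilizers and kernels are closed, and the closure of a small subgroup is small.

**Lemma 2.1.** *Let $\Gamma$ have $d$ generators, and let $\Gamma_0$ be the intersection of the kernels of all homomorphisms $\Gamma\to\mathrm{Mod}/M_0$. On conjugacy classes of non-elementary homomorphisms $\Gamma\to\mathrm{Mod}$, restriction to the finite-index subgroup $\Gamma_0$ is at most $[\mathrm{Mod}:M_0]^d$-to-one.*

*Proof.* If $\varphi=\varphi'$ on $\Gamma_0$, then $\varphi(\gamma)^{-1}\varphi'(\gamma)$ centralizes $\varphi(\Gamma_0)$ for every $\gamma\in\Gamma$. The centralizer of a non-elementary group is finite, so it has order at most $[\mathrm{Mod}:M_0]$. ∎

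## 3. A splitting visible in finite quotients

In this section $\Gamma$ is finitely generated, and the $\varphi_k:\Gamma\to M_0$ are non-elementary and pairwise non-conjugate in $\mathrm{Mod}$.

### 3.1. Set-up

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$; "almost all $k$" refers to $\omega$. In this section, *markings*, *domains* and *points of $\mathcal C(Y)$* are sequences of such objects, modulo equality for almost all $k$. The group $\Gamma$ acts on them through $(\varphi_k)$. A distance is *finite* if it is bounded on a set belonging to $\omega$. The classes of points of $\mathcal C(Y)$ at finite distance from one another are its *galaxies*.

Let $\Gamma_Y$ be the stabilizer of $Y=(Y_k)$. If $Y$ is non-annular, we have a homomorphism $\psi=\psi_Y:\Gamma_Y\to\prod_\omega G_{Y_k}$ to a torsion-free group.

A subgroup $C\le\Gamma$ is *$\omega$-small* if, for each finitely generated $C_0\le C$, the group $\varphi_k(C_0)$ is small for almost all $k$. This holds if $C\le\Gamma_Y$ with $Y\ne S$, and also if $\psi_S(C)$ is abelian.

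Define
$$C^\dagger=\bigcup\{\overline{C_0}: C_0\le C\text{ finitely generated}\},$$
with closures taken in $\Gamma$. The union is directed, so $C^\dagger$ is a subgroup and $C^{\dagger\dagger}=C^\dagger$. Say that $C$ is *$\dagger$-closed* if $C^\dagger=C$.

**Lemma 3.1.** *The group $\Gamma_Y$ is $\dagger$-closed. If $Y$ is non-annular, so are $\ker\psi$ and, for each $a\in\Gamma_Y$, the preimage under $\psi$ of the centralizer of $\psi(a)$. If $D\le\Gamma_Y$ and $\psi(D)$ is abelian, then $\psi(D^\dagger)$ is abelian.*

*Proof.* Each $\varphi_k$ is continuous. So for closed subgroups $P_k\le M_0$, the group $\{\gamma:\varphi_k(\gamma)\in P_k\text{ for almost all }k\}$ is $\dagger$-closed. By (M6), the three listed groups have this form. For the last assertion, $\psi(D^\dagger)$ centralizes $\psi(D)$ by what we just proved. Applying this again, $\psi(D^\dagger)$ centralizes itself. ∎

Call a one-edge splitting of a subgroup of $\Gamma$ over $C$ *visible* if it is an HNN extension, or an amalgam $A*_CB$ with $A\not\subset C^\dagger$ and $B\not\subset C^\dagger$. The aim of this section is:

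**Proposition 3.2.** *$\Gamma$ has a visible splitting over an $\omega$-small subgroup.*

### 3.2. One curve graph

Let $Y$ be a domain, $A=\Gamma_Y$, and $x\in\mathcal C(Y)$. Assume:

$(*)$ $A=\langle C,a_1,\dots,a_r\rangle$ for a subgroup $C$ preserving the galaxy of $x$, and $\lambda=\max_i d(x,a_ix)$ is infinite.

Then $A$ acts on the $\mathbb R$-tree $T=\lim_\omega(\mathcal C(Y_k),x_k,d/\lambda_k)$. The base point is fixed by $C$ but not by $A$.

For the rest of §3.2, $Y$ is non-annular, so the action factors through $L=\psi(A)$. Arcs and tripods are non-degenerate, and their stabilizers are pointwise stabilizers. The next lemma is a variant of standard limit-group arguments; compare [GH].

**Lemma 3.3.** *Tripod stabilizers in $L$ are trivial. Suppose that $u\in L\setminus\{1\}$ fixes an arc $I$, and let $Z(u)$ be its centralizer in $L$. Then:*

1. *$Z(u)$ is abelian, and it contains every $h\in L$ with $huh^{-1}\in Z(u)$;*
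2. *$Z(u)$ contains the stabilizer of every subarc of $I$;*
3. *every elliptic element of $Z(u)$ fixes $I$.*

*Proof.* Write an arc $J$ as the limit of geodesics $c_k:[-l_k,l_k]\to\mathcal C(Y_k)$. Suppose $h\in L$ preserves $J$. Put $\epsilon(h)=1$ if $h$ fixes $J$, and $\epsilon(h)=-1$ if it reverses $J$. By thinness of quadrilaterals, there are numbers $t_k(h)=o(\lambda_k)$ such that, for almost all $k$,
$$d\big(h_kc_k(s),\,c_k(\epsilon(h)s+t_k(h))\big)\le\kappa\qquad(|s|\le l_k/2).$$
Here $\kappa$ depends only on the hyperbolicity constant. Consequently
$$|t_k(hh')-t_k(h)-\epsilon(h)t_k(h')|\le3\kappa. \tag{1}$$
Acylindricity, applied to $c_k(0)$ and $c_k(l_k/2)$, gives:

(F) For each $R$, only finitely many $h\in L$ fixing $J$ satisfy $|t_k(h)|\le R$ for almost all $k$.

An element fixing a tripod moves the centres of the approximating triangles by a uniformly bounded amount. Its shifts $t_k$ along a leg are therefore uniformly bounded. By (F) the tripod stabilizer is finite, hence trivial.

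*Part 1.* Take $J=I$. As $u$ has infinite order, (F) gives a power $v$ of $u$ such that $|t_k(v)|$ exceeds any prescribed constant for almost all $k$. For $p=c_k(0)$ we have
$$d(p,v_k^2p)-d(p,v_kp)\ge|t_k(v)|-3\kappa .$$
So $v_k$, and hence $u_k$, is loxodromic. By acylindricity, the stabilizer $E_k\le G_{Y_k}$ of its pair of endpoints is virtually cyclic. Being torsion-free, $E_k$ is infinite cyclic, and it is the centralizer of each non-zero power of $u_k$. An element conjugating $u_k$ into $E_k$ preserves the pair of endpoints. This proves part 1, and shows that $Z(u^j)=Z(u)$ for $j\neq0$.

*Part 2.* Let $h$ fix a subarc $J\subset I$. By (1) and (F), the commutators $[h,u^i]$ take finitely many values. So $h$ commutes with a non-zero power of $u$, and $h\in Z(u)$.

*Part 3.* The fixed set of $u$ is a closed subtree without tripods, hence an interval. An elliptic $h\in Z(u)$ preserves this interval and fixes a point of it. If $h$ does not fix it pointwise, then $h$ reverses an arc $J$ fixed by $u$. Applying (1) to $hu^j=u^jh$ gives $|t_k(u^j)|\le3\kappa$ for each $j$ and almost all $k$. This contradicts (F). ∎

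Thus arc stabilizers in $L$ are abelian. Moreover, an arc with non-trivial stabilizer has the same stabilizer as each of its subarcs. We also obtain:

**Lemma 3.4.** *If $D\le A$ fixes an arc $I$, then every elliptic element of $D^\dagger$ fixes $I$.*

*Proof.* If $\psi(D)=1$, then $\psi(D^\dagger)=1$ by Lemma 3.1. Otherwise choose $1\ne u\in\psi(D)$. Then $\psi(D)\le Z(u)$, so $\psi(D^\dagger)\le Z(u)$ by Lemma 3.1. Apply Lemma 3.3(3). ∎

We use the following special case of Guirardel's relative Rips machine [Gui, Theorem 5.1].

> Let $L$ be generated by a subgroup $H$ and finitely many further elements. Let $L$ act minimally and without a fixed point on an $\mathbb R$-tree, with $H$ elliptic. Assume that tripod stabilizers are trivial, and that each arc with non-trivial stabilizer has the same stabilizer as all its subarcs. Then either $L$ splits non-trivially over the trivial group relative to $H$, or the tree has an invariant transverse covering by subtrees $R$, each of one of the following types for the action of its setwise stabilizer $L_R$:
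>
> * *simplicial*;
> * *axial*: $R$ is a line, and $L_R$ acts through a finitely generated group with dense orbits;
> * *Seifert*: modulo its kernel, the action is dual to an arational measured foliation on a compact $2$-orbifold.

A transverse covering consists of closed subtrees that pairwise meet in at most one point, such that each arc is covered by finitely many of them. Its *skeleton* is the simplicial incidence tree of these subtrees and their intersection points. Suppose $L_R$ has a splitting in which all stabilizers of points of $R$ are elliptic. Refining the skeleton at $R$ extends it to a splitting of $L$ relative to $H$ with the same edge group.

**Lemma 3.5.** *Assume $(*)$, with $Y$ non-annular.*

1. *If $A$ fixes a point of $T$, then $A\not\subset C^\dagger$.*
2. *Otherwise $A$ has a visible splitting, relative to $C$, over a subgroup $D$ with $\psi(D)$ abelian.*

*Proof.* *Part 1.* The group $C$ fixes the arc from the base point to a point fixed by $A$. If $A\subset C^\dagger$, Lemma 3.4 shows that $A$ fixes the base point, which is false.

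*Part 2.* Apply Guirardel's theorem to the minimal subtree, with $H=\psi(C)$. We pull splittings of $L$ back to $A$. A splitting over the trivial group pulls back to a visible one, since $\ker\psi$ is $\dagger$-closed. So assume there is a transverse covering. There are three cases.

*Some non-simplicial piece $R$ is a line.* We claim that $L_R$ is abelian and acts by translations. If it acts faithfully, this follows from torsion-freeness. If some $u\ne1$ fixes $R$, then $L_R\le Z(u)$ by Lemma 3.3(1,2), and Lemma 3.3(3) excludes reflections. The group of translations is finitely generated and non-trivial. So there is an epimorphism $L_R\to\mathbb Z$ killing all point stabilizers. This yields an HNN splitting of $L$ over an abelian group, relative to $H$.

*Some Seifert piece $R$ is not a line.* Then $R$ contains a tripod, so $L_R$ acts faithfully. Being torsion-free, $L_R$ is the fundamental group of a compact surface of negative Euler characteristic. Point stabilizers are trivial or peripheral.

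The surface is neither a pair of pants nor a twice-holed projective plane, since these carry no arational foliation. It therefore contains an essential, non-peripheral, two-sided simple closed curve that bounds no Möbius band. This curve gives a cyclic splitting of $L$ relative to $H$, which is an HNN extension or an amalgam of two non-abelian groups. Its pull-back is visible by the last assertion of Lemma 3.1.

*All pieces are simplicial.* Then the minimal subtree is simplicial, and we subdivide it to avoid inversions. If the quotient graph is not a tree, we get an HNN splitting over an edge stabilizer. Otherwise an edge gives $A=A_1*_DA_2$. Each $A_i$ is generated by vertex stabilizers, and $A_i\ne D$ by minimality. So $A_i$ contains an elliptic element not fixing the edge. By Lemma 3.4, this element is not in $D^\dagger$. ∎

### 3.3. Proof of Proposition 3.2

**Step 1: choice of a marking.** Call a domain $Y$ *active* for a marking $\mu$ if the projections $\pi_Y(\gamma\mu)$, $\gamma\in\Gamma$, do not all lie in one galaxy. The set of active domains is $\Gamma$-invariant. It is non-empty: otherwise (M1) would bound the displacement of $\mu_k$ by the generators, and almost all $\varphi_k$ would lie in finitely many conjugacy classes.

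Let $m(\mu)$ be the largest complexity of an active domain. Fix $\gamma\in\Gamma$. The numbers
$$\max\{d_W(\mu_k,\varphi_k(\gamma)\mu_k):\xi(W)>m(\mu)\}$$
are bounded for almost all $k$, since otherwise the maximizing domains would form an active domain. By (M2), only finitely many domains $Y$ of complexity $m(\mu)$ have $d_Y(\mu,\gamma\mu)$ infinite.

Every active domain has a translate $Y$ with $d_Y(\mu,s\mu)$ infinite for some generator $s$. So the active domains of complexity $m(\mu)$ form a finite number $r(\mu)$ of orbits. Choose $\mu$ with $(m(\mu),r(\mu))$ lexicographically minimal.

Suppose $m(\mu)=\xi(S)$. Then $S$ is active for every marking. Choose vertices $x_k\in\mathcal C(S)$ minimizing the maximal displacement by the generators. Condition $(*)$ holds with $A=\Gamma$ and $C=1$, and the choice of $x_k$ excludes a fixed point in $T$. Lemma 3.5(2) then finishes the proof.

From now on $m(\mu)<\xi(S)$. Fix one orbit $\mathcal Y$ of active domains of complexity $m(\mu)$. Distinct members of $\mathcal Y$ have intersecting boundaries.

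**Step 2: a tree.** The following construction is a simplicial analogue of those in [BBF, BDS].

For distinct $Y,Z\in\mathcal Y$, let $Z_Y$ be the galaxy of $\pi_Y(\partial Z)$. Let $v=(v_Y)_{Y\in\mathcal Y}$ be a tuple in which $v_Y$ is a galaxy of $\mathcal C(Y)$. Call $v$ *consistent* if, for all $Y\ne Z$,
$$v_Y=Z_Y\quad\text{or}\quad v_Z=Y_Z. \tag{2}$$
By (M3), each marking $\nu$ gives a consistent tuple $v(\nu)$. Taking a marking that contains $\partial W$ shows that (2) also holds with $v$ replaced by any $W\in\mathcal Y\setminus\{Y,Z\}$.

Form a bipartite graph whose vertices are the consistent tuples and the members of $\mathcal Y$. Join $v$ to $Y$ if $v_Z=Y_Z$ for all $Z\ne Y$. The $Z$-coordinate is constant along any path avoiding $Z$, while distinct neighbours of $Z$ have distinct $Z$-coordinates. So the graph has no cycles.

We claim that consistent tuples $v,w$ lie in the same component if $\Delta=\{Y:v_Y\ne w_Y\}$ is finite. Put $\Delta_Y=\{Z\ne Y:v_Z\ne Y_Z\}$. Let $Y\in\Delta$ and $Z\in\Delta_Y$.

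* By (2), $v_Y=Z_Y$. Hence $w_Y\ne Z_Y$, and so $w_Z=Y_Z\ne v_Z$. Thus $Z\in\Delta$.
* Let $W\in\Delta_Z$. Then $W\ne Y$, because $v_Y=Z_Y$. By (2), $W_Z=v_Z\ne Y_Z$. Applying (2) with $Y$ in place of $v$ gives $Y_W=Z_W\ne v_W$. Thus $\Delta_Z\subset\Delta_Y\setminus\{Z\}$.

So if $Y\in\Delta$ minimizes $|\Delta_Y|$, then $\Delta_Y$ is empty, which means that $v$ is adjacent to $Y$. Replacing $v_Y$ by $w_Y$ gives another consistent tuple adjacent to $Y$. The claim follows by induction on $|\Delta|$.

By Step 1, the component $\mathsf T$ of $v(\mu)$ contains every $v(\gamma\mu)$. It is therefore a $\Gamma$-invariant tree. Its edge stabilizers fix proper domains, so they are $\omega$-small.

**Step 3: $\Gamma$ fixes no vertex of $\mathsf T$.** Each $Y\in\mathcal Y$ has infinite orbit, since finite-index subgroups of $\Gamma$ are finitely generated and have non-elementary images. Suppose that $\Gamma$ fixes a tuple $v$. Then $v\ne v(\mu)$, since the members of $\mathcal Y$ are active.

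The neighbour of $v$ in the direction of $v(\mu)$ has infinite orbit. So there are $\gamma_1,\gamma_2,\gamma_3$ such that the three segments $[v,v(\gamma_i\mu)]$ pairwise meet only at $v$. Let $\nu$ be a centroid of the $\gamma_i\mu$.

Each $Z\in\mathcal Y$ lies on at most one of these segments. Hence at least two of the $\gamma_i\mu$ project into the galaxy $v_Z$, and by (M4) so does $\nu$. Thus $v(\nu)=v$. Since $v$ is fixed, no member of $\mathcal Y$ is active for $\nu$.

Moreover, $\gamma\nu$ is a centroid of the $\gamma\gamma_i\mu$ for each $\gamma$. So a domain that is inactive for $\mu$ is inactive for $\nu$. This contradicts the minimality of $(m(\mu),r(\mu))$.

**Step 4: visibility.** Consider the finite quotient graph of the minimal subtree of $\mathsf T$. If it is not a tree, we have the required HNN splitting. Otherwise lift it to $\mathsf T$. Each leaf, with its incident edge, gives a splitting
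$$\Gamma=A*_CB,$$
where $A\ne C$ is the stabilizer of the leaf. We show that either $A\not\subset C^\dagger$ or the proposition holds.

Suppose the leaf is a tuple, adjacent to $Y$. Then $C=A\cap\Gamma_Y$, so $A\not\subset\Gamma_Y$. But $C^\dagger\subset\Gamma_Y$ by Lemma 3.1.

Suppose the leaf is a domain $Y$, adjacent to $v$. Then $A=\Gamma_Y$, and $C$ is the stabilizer in $A$ of the galaxy $v_Y$. As $\Gamma$ is finitely generated, $A$ is generated by $C$ and finitely many elements. So $(*)$ holds for any $x\in v_Y$.

* If $Y$ is annular, then $T$ is a line on which $A$ acts by translations. The image is finitely generated and non-trivial, and $C$ acts trivially. An epimorphism $A\to\mathbb Z$ killing $C$ gives an HNN splitting of $A$ relative to $C$.
* If $Y$ is non-annular, Lemma 3.5 gives either $A\not\subset C^\dagger$ or a visible splitting of $A$ relative to $C$.

A visible splitting of $A$ relative to $C$ extends to a visible splitting of $\Gamma$: amalgamate $B$ to the vertex group containing $C$. Its edge group lies in $\Gamma_Y$, so it is $\omega$-small, and the proposition holds.

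We may therefore assume that two distinct leaves give splittings $\Gamma=A*_CB=A'*_{C'}B'$ with $A\not\subset C^\dagger$ and $A'\not\subset C'^\dagger$. Here $A'\subset B$ and $A\subset B'$. If the first splitting is not visible, then $C'\subset B\subset C^\dagger$, so $C'^\dagger\subset C^\dagger$. Hence $A\not\subset C'^\dagger$, and the second splitting is visible. ∎

## 4. Proof of Theorem C

By Lemma 2.1, after passing to a finite-index subgroup and a subsequence, we are in the setting of §3. Take a visible splitting of $\Gamma$ over an $\omega$-small group $C$. For an amalgam $A*_CB$, choose $a\in A\setminus C^\dagger$ and $b\in B\setminus C^\dagger$, and put $w=ab$. For an HNN extension $A*_C$, let $w$ be the stable letter.

**Reduction to a finitely generated edge group.** For finitely generated $C_0\le C$, let $\widehat\Gamma$ be $A*_{C_0}B$, respectively $A*_{C_0}$. The direct limit of these groups is $\Gamma$. Since $\Gamma$ is finitely presented, for $C_0$ large enough the natural map $\pi:\widehat\Gamma\to\Gamma$ has a homomorphic section $\sigma$ with $\sigma(w)=w$. Fix such a $C_0$, and put
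$$\mathcal K=\{k:\varphi_k(C_0)\text{ is small}\}\in\omega.$$

Through $\sigma$, the group $\Gamma$ acts on the Bass–Serre tree $\widehat T$ of $\widehat\Gamma$, and $w$ is hyperbolic. Applying $\pi$ shows that each edge stabilizer $E\le\Gamma$ lies in a conjugate of $C_0$. Hence $\varphi_k(E)$ is small for every $k\in\mathcal K$.

**The free quotient.** Let $q:\Gamma\to Q$ be an epimorphism onto a finite group. In the amalgam case we require $q(a),q(b)\notin q(C_0)$. By visibility, this holds for all sufficiently fine $q$.

Let $V_q$ be the virtually free group $q(A)*_{q(C_0)}q(B)$, respectively $q(A)*_{q(C_0)}$. Define $\theta_q$ as the composite $\Gamma\xrightarrow{\sigma}\widehat\Gamma\to V_q$. Its composite with the natural map $V_q\to Q$ is $q$. The element $\theta_q(w)$ is hyperbolic in the Bass–Serre tree of $V_q$, and $\theta_q(E)$ is finite for each edge stabilizer $E$ of $\widehat T$.

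Suppose $\theta_q(\Gamma)$ is virtually cyclic. Then it preserves the axis of $\theta_q(w)$, on which it acts through a subgroup of the infinite dihedral group. So the second derived subgroup $\Gamma^{(2)}$ fixes this axis pointwise. Hence $q(\Gamma^{(2)})$ lies in a conjugate of $q(C_0)$, and by normality in $q(C_0)$ itself.

If this happened for all $q$, we would have $\Gamma^{(2)}\subset\overline{C_0}$. For $k\in\mathcal K$, the group $\varphi_k(\Gamma^{(2)})$ would be small by (M6), hence trivial by (M5). This is impossible, because $\varphi_k(\Gamma)$ contains a non-abelian free group.

So for some $q$, the group $\theta_q(\Gamma)$ has a non-abelian free subgroup $F$ of finite index. Put $\Gamma'=\theta_q^{-1}(F)$ and $\theta=\theta_q|_{\Gamma'}$. Then $\theta$ kills all stabilizers in $\Gamma'$ of edges of $\widehat T$.

**Normal subgroups.** Let $k\in\mathcal K$. Let $N$ be a finitely generated normal subgroup of a finite-index subgroup $\Gamma_1\le\Gamma'$.

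Suppose $N$ fixes a point of $\widehat T$. Its fixed subtree is $\Gamma_1$-invariant, so it contains the axis of $w$. Thus $N$ fixes an edge. It follows that $\theta(N)=1$ and that $\varphi_k(N)$ is small. By (M5), $\varphi_k(N)=1$.

Suppose $N$ fixes no point. Being finitely generated, it has a unique minimal subtree, with finitely many $N$-orbits of edges. This subtree is $\Gamma_1$-invariant. So if $E\le\Gamma_1$ is the stabilizer of one of its edges, then $NE$ has finite index in $\Gamma_1$. Since $\theta(E)=1$, we get $\theta(N)\ne1$. Since $\varphi_k(E)$ is small and $\varphi_k(NE)$ is non-elementary, we get $\varphi_k(N)\ne1$. ∎

## 5. Proofs of Theorem A and Corollary D

We use the following standard properties of compactifiable manifolds. They have smooth compactifications with simple normal crossing boundary, finitely presented fundamental groups, and no non-constant bounded holomorphic functions. Finite unramified covers of compactifiable (respectively quasi-Kähler) manifolds are again compactifiable (respectively quasi-Kähler). We also use that $\mathcal T$ is biholomorphic to a bounded domain.

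Choose a finite characteristic cover of $S$, ramified at every puncture, whose compactification has genus $h\ge2$. The lifts of mapping classes form an extension of $\mathrm{Mod}$ by the deck group. The deck group acts faithfully on the mod $3$ homology of the compactified cover. So the lifts acting trivially on this homology map isomorphically onto a finite-index subgroup of $\mathrm{Mod}$. We take $M_0$ inside this subgroup.

The manifold $\mathcal M=\mathcal T/M_0$ then carries a family of closed genus $h$ curves with level $3$ structure. The resulting map $j$ from $\mathcal M$ to the coarse moduli space of genus $h$ has fibres of bounded cardinality. Indeed, a curve of genus $h$ has boundedly many groups of automorphisms, and the original punctured curve is the quotient by one of them with the branch points removed. By Torelli's theorem, the period map $J:\mathcal M\to\mathcal A_h[3]$ has finite fibres.

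A family over $X$ with monodromy in $M_0$ is given by a holomorphic map $X\to\mathcal M$.

**Lemma 5.1.** *Let $X$ be compactifiable and $f:X\to\mathcal M^r$ holomorphic. There are a smooth compactification $\overline X$, a holomorphic surjection $p:\overline X\to\overline W$ with connected fibres onto a normal projective variety, and a smooth dense Zariski open set $W\subset\overline W$ such that, with $U=X\cap p^{-1}(W)$:*

1. *$p:U\to W$ is a submersion and a $C^\infty$ fibre bundle, with connected compactifiable fibres;*
2. *$f|_U=f_W\circ p$ for a holomorphic map $f_W:W\to\mathcal M^r$ with finite fibres.*

*Proof.* Choose $\overline X$ with simple normal crossing boundary. Borel's extension theorem [Bor] says that a holomorphic map from a product of discs and punctured discs to $\mathcal A_h[3]$ extends to the polydisc, with values in the projective Baily–Borel compactification. This is a local statement, so $J^r\circ f$ extends to $\overline X$.

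Let $p$ be the connected-fibre part of the Stein factorization of the extension. Its target is finite over a projective variety, hence projective. Generic smoothness on $\overline X$ and on the boundary strata, together with Ehresmann's theorem, gives $W$ satisfying part 1.

As $J$ has finite fibres, $f$ is constant on the connected fibres of $U\to W$. So it descends to $W$. The fibres of $f_W$ are finite because those of $J^r\circ f_W$ are. ∎

In particular $\dim W$ is the generic rank of $f$. The map $\pi_1U\to\pi_1X$ is onto, so the image in $\pi_1X$ of the fundamental group of a fibre is a finitely generated normal subgroup. We call it the *fibre group*.

The next lemma is known over curves; see [Sh] and [DW].

**Lemma 5.2.** *A non-isotrivial family over a compactifiable manifold has non-elementary monodromy.*

*Proof.* Pass to a finite cover, apply Lemma 5.1, and restrict to a curve in $W$. We are reduced to a non-constant holomorphic map $B\to\mathcal M$ from a smooth algebraic curve.

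By Shiga [Sh], its monodromy group is infinite and irreducible. Such a subgroup of $M_0$ is non-elementary or infinite cyclic [Iv]. In the second case a $\mathbb Z$-cover of $B$ would carry a non-constant bounded holomorphic function. But $B$ is recurrent, and abelian covers of recurrent manifolds have no non-constant bounded harmonic functions [LS]. ∎

A holomorphic surjection from a quasi-Kähler manifold to a smooth algebraic curve is *admissible* if it extends, with connected fibres, to normal crossing compactifications. Over the complement of a finite set, it is a fibre bundle with connected compactifiable fibres. For a finitely presented group $G$, consider the algebraic set
$$\Sigma(G)=\{\chi\in\mathrm{Hom}(G,\mathbb C^*):H^1(G,\mathbb C_\chi)\ne0\}.$$
Arapura's theorem ([Arp]; see [DPS, Theorem 6.2]) says the following for quasi-Kähler $W$. Each positive-dimensional irreducible component of $\Sigma(\pi_1W)$ through $1$ equals $q^*\mathrm{Hom}(\pi_1B,\mathbb C^*)$ for an admissible map $q:W\to B$. It has this well-known consequence.

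**Lemma 5.3.** *Let $W$ be quasi-Kähler and $\theta:\pi_1W\to F$ an epimorphism onto a non-abelian free group. Then $\theta$ kills the fundamental group of the general fibre of some admissible map $q:W\to B$.*

*Proof.* The torus $\theta^*\mathrm{Hom}(F,\mathbb C^*)$ lies in $\Sigma(\pi_1W)$, hence in some $q^*\mathrm{Hom}(\pi_1B,\mathbb C^*)$. So $\theta$ sends the fibre group of $q$ into $[F,F]$. A finitely generated normal subgroup of infinite index in $F$ is trivial. ∎

**Proof of Theorem A.** Suppose there are infinitely many pairwise non-conjugate homomorphisms $\varphi_k$ with the stated property. They are non-elementary by Lemma 5.2. Take $\Gamma'$, $\theta$ and $\mathcal K$ from Theorem C. Fix one $k\in\mathcal K$, with its manifold $X$ and homomorphism $\rho$.

After replacing $X$ by a finite cover, $\Gamma_1=\rho(\pi_1X)$ is a finite-index subgroup of $\Gamma'$, and the family is given by a map $f:X\to\mathcal M$. Apply Lemma 5.1. Then $\dim W\ge2$.

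Let $N_1$ be the image under $\rho$ of the fibre group of $U\to W$. It is finitely generated and normal in $\Gamma_1$, and $\varphi_k(N_1)=1$. By Theorem C, $\theta(N_1)=1$. So $\theta\rho$ descends to a homomorphism from $\pi_1W$ onto the non-abelian free group $\theta(\Gamma_1)$.

Since $W$ is quasi-projective, Lemma 5.3 gives an admissible map $q:W\to B$ such that this homomorphism kills $\pi_1W_b$ for the general fibre $W_b$.

Over the complement of a finite subset of $B$, the map $qp:U\to B$ is a composite of two fibre bundles. Its fibre $U_b$ is connected and has finitely generated fundamental group. Therefore $N_2=\rho(\pi_1U_b)$ is finitely generated and normal in $\Gamma_1$. By construction $\theta(N_2)=1$. By Theorem C, $\varphi_k(N_2)=1$.

As $\pi_1U_b\to\pi_1W_b$ is onto, $f_W|_{W_b}$ lifts to the bounded domain $\mathcal T$, so it is constant. But $\dim W_b\ge1$ and $f_W$ has finite fibres. This is a contradiction. ∎

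**Proof of Corollary D.** Suppose there is an infinite sequence of pairwise non-conjugate exceptions $\varphi_k$. Apply Theorem C, and let $X'$ be the cover corresponding to $\Gamma'$. By Lemma 5.3, $\theta$ kills the fibre group of an admissible map $X'\to B$. Then so does $\varphi_k$ for every $k\in\mathcal K$, a contradiction. ∎

## 6. Proof of Theorem B

Let $X$ be compactifiable with $\pi_1X=\Gamma$.

**Step 1: a non-isotrivial family is determined by its monodromy.** Over algebraic curves this is the rigidity theorem of Imayoshi and Shiga [IS]: two non-constant holomorphic maps from the universal cover to $\mathcal T$ that are equivariant for the same homomorphism coincide.

Let $\Phi_1,\Phi_2$ be two such maps over $X$. After passing to a finite cover, they define a map to $(\mathcal T\times\mathcal T)/M_0$, which is a covering space of $\mathcal M^2$. By Lemma 5.1 with $r=2$, and connectedness of the fibres, this map descends to a quasi-projective variety $W$. A general point of $W$ lies on a smooth algebraic curve along which both components are non-constant. So $\Phi_1=\Phi_2$.

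It thus suffices to count monodromies. By Lemmas 2.1 and 5.2, we may replace $X$ by the cover corresponding to $\Gamma_0$ and consider only non-constant maps $f:X\to\mathcal M$. Theorem A handles those of rank at least $2$. It remains to bound the number of maps of rank $1$.

**Step 2: factorization.** Let $f$ have rank $1$. In Lemma 5.1, $\overline W$ is then a smooth projective curve. Put $B=p(X)\supset W$. Since $p$ is open, $f_W$ extends over the finite set $B\setminus W$ by the removable singularity theorem. Thus $f=f_B\circ p$.

The map $p_*:\Gamma\to\pi_1B$ is onto, and $\pi_1B$ is non-abelian by Lemma 5.2. So $B$ has negative Euler characteristic and $b_1(B)\le b_1(\Gamma)$. In particular, $B$ has one of finitely many topological types, determined by $\Gamma$.

By Caporaso's theorem [Cap], the number of possible maps $j\circ f_B$ from a given $B$ is bounded in terms of $h$ and the topological type of $B$. Let $e$ bound the cardinality of the fibres of $j$. Among any $e+1$ holomorphic maps $B\to\mathcal M$ with the same composite with $j$, two agree on an uncountable set, hence everywhere. So for each $p$ the number of maps $f_B$ is bounded in terms of $\Gamma,g,n$.

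**Step 3: counting the maps $p$.** We show that, up to isomorphism of the target, the number of such maps $p:X\to B$ is at most the number of irreducible components of $\Sigma(\Gamma)$. For quasi-Kähler $X$ this is contained in Arapura's work. The following argument needs no Kähler hypothesis.

The torus $T_p=p^*\mathrm{Hom}(\pi_1B,\mathbb C^*)$ lies in $\Sigma(\Gamma)$. Let $Z$ be an irreducible component containing it, and let $N$ be the fibre group of $p$. We claim that every character in $Z$ is trivial on $N$.

Choose $\gamma\in\Gamma$ with non-zero image in $H_1(B,\mathbb Z)$. The group $\Lambda=\langle N,\gamma\rangle=N\rtimes\mathbb Z$ is finitely generated. Take $\chi_0\in T_p$ with $\chi_0(\gamma)$ generic. Since $H^1(N,\mathbb C)$ is finite-dimensional, the inflation–restriction sequence gives $H^1(\Lambda,\mathbb C_{\chi_0})=0$. By semicontinuity, $H^1(\Lambda,\mathbb C_\chi)=0$ for all $\chi$ in a Zariski neighbourhood of $\chi_0$.

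If such a $\chi$ is non-trivial on $N$, then the restriction $H^1(\Gamma,\mathbb C_\chi)\to H^1(N,\mathbb C_\chi)$ is injective. It factors through $H^1(\Lambda,\mathbb C_\chi)=0$, so $\chi\notin\Sigma(\Gamma)$. Thus the characters in a non-empty open subset of $Z$ are trivial on $N$. The claim follows by irreducibility.

Now let $p':X\to B'$ be another such map, with $T_{p'}\subset Z$. Then $p'_*(N)$ is a finitely generated normal subgroup of $\pi_1B'$ contained in its commutator subgroup. Since $\pi_1B'$ is a non-abelian free or surface group, $p'_*(N)=1$. So the restriction of $p'$ to a general fibre of $p$ lifts to the disc, and is constant.

As in Step 2, it follows that $p'=u\circ p$ for a holomorphic map $u:B\to B'$. By symmetry, $u$ is an isomorphism. Each component of $\Sigma(\Gamma)$ therefore accounts for at most one $p$. Together with Step 2, this proves Theorem B. ∎
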